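\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Sym}{\operatorname{Sym}_0}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Anti-de Sitter spacetimes over non-geometric 3--manifolds]
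{Anti-de Sitter spacetimes over\\ non-geometric three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barbot et al.\ asked whether every closed Cauchy hypersurface of an anti-de
Sitter spacetime is homeomorphic to a quotient of a product of two hyperbolic
spaces. The answer is known to be yes in dimension $2+1$ and no in dimensions
$4+1$ and higher. We show that it is no in the remaining dimension $3+1$, and we
determine exactly which graph manifolds occur: those which are chargeless and
bipartite. We also show that, under a cohomological hypothesis, the cusps of a
hyperbolic three-manifold open up to flat tori along which it can be glued. In
particular, the double of every hyperbolic two-bridge link exterior is a Cauchy
hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

A globally hyperbolic spacetime is diffeomorphic to $N\times\RR$, where $N$ is a
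Cauchy hypersurface. When $N$ is closed and the spacetime has constant
curvature, one may hope to list the manifolds $N$ that occur. In dimension $3+1$
it is natural to seek this list in terms of the geometric decomposition of $N$.
For flat spacetimes the answer is due to Scannell~\cite{Sca01}: $N$ must carry
one of the geometries $\RR^3$, $\HH^2\times\RR$ or $\HH^3$. In particular, its
decomposition is trivial.

This article concerns spacetimes of curvature $-1$, called anti-de Sitter (AdS)
spacetimes. In dimension $d+1$, the classical examples have as Cauchy
hypersurface a compact quotient of $\HH^p\times\HH^q$ with $p+q=d$.
Question~5.1 of the problem list~\cite{BBD} asks whether any other topology is
possible. By the work of Mess~\cite{Mess}, none is when $d=2$. Other topologies
were found by Lee--Marquis~\cite{LM} for $4\le d\le 8$, using reflection groups,
and by Monclair--Schlenker--Tholozan~\cite{MST} for all $d\geq4$, using
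Gromov--Thurston manifolds. These constructions produce Gromov hyperbolic
groups. By geometrization, no such construction can give a new topology when
$d=3$. That is the case treated here.

All three-manifolds below are orientable, and connected unless stated otherwise.
We call a closed three-manifold an \emph{AdS Cauchy manifold} if it is
diffeomorphic to a Cauchy hypersurface of a maximal globally hyperbolic AdS
spacetime. A closed irreducible three-manifold that carries no Thurston geometry
is cut by tori and Klein bottles into hyperbolic and Seifert fibered
\emph{blocks}. It is a \emph{graph manifold} if all the blocks are Seifert
fibered. A graph manifold is \emph{chargeless} if Dehn filling any block along
the fibers of its neighbors gives a Seifert manifold of Euler number zero. It is
\emph{bipartite} if the blocks can be given two colors so that the two sides of
each decomposing surface have different colors. This excludes Klein bottles,
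which are one-sided.

\begin{theorem}\label{thm:graph}
A graph manifold is an AdS Cauchy manifold if and only if it is chargeless and
bipartite.
\end{theorem}

Hyperbolic blocks occur as well.

\begin{theorem}\label{thm:double}
Let $M$ be a compact three-manifold with non-empty boundary whose interior is
hyperbolic of finite volume. If $M$ is infinitesimally AdS rigid rel boundary,
then its double is an AdS Cauchy manifold.
\end{theorem}

The hypothesis is the injectivity of $H^1(M;\RR^{3,1})\to H^1(\partial
M;\RR^{3,1})$. It has been studied by Kapovich~\cite{Kap94},
Scannell~\cite{Sca02} and Francaviglia--Porti~\cite{FP} in connection with
deformations into $\SO(4,1)$. It holds for the exterior of every hyperbolic
two-bridge knot or link (Lemma~\ref{lem:twobridge}). Either theorem gives:

\begin{corollary}
Question~5.1 of~\cite{BBD} has a negative answer in dimension $3+1$.
\end{corollary}

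The simplest example is obtained from two copies of $\Sigma\times S^1$, with
$\Sigma$ a one-holed torus, by a gluing that exchanges the two circle factors of
the boundary. This is a flip manifold in the sense of Kapovich--Leeb~\cite{KL}.
The AdS spacetime over it is elementary, although we know of no reference for
it. If instead $\Sigma$ is a two-holed torus and the two boundary tori of
$\Sigma\times S^1$ are glued to each other by a flip, the result is chargeless
but not bipartite. It is not an AdS Cauchy manifold, but it has a double cover
which is. Hagen--Przytycki~\cite{HaP} proved that a graph manifold is chargeless
exactly when its fundamental group is virtually compact special. We obtain:

\begin{corollary}\label{cor:virtual}
A graph manifold $N$ has a finite cover that is an AdS Cauchy manifold if and
only if $\pi_1N$ is virtually compact special. In that case a cover of degree at
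most two suffices.
\end{corollary}

We do not classify the AdS Cauchy manifolds that have a hyperbolic block. For
these we give only the constructions of Theorems~\ref{thm:double}
and~\ref{thm:mixed} and the obstructions of Theorem~\ref{thm:obstruction}.

\subsection{Spacelike structures with crown boundary}
Our strategy comes from the work of Ballas--Danciger--Lee~\cite{BDL} on convex
projective structures. They open the cusps of a hyperbolic manifold by
intersecting its deformations with a slice of diagonalizable peripheral
representations. They then glue along the resulting tori wherever the holonomies
match. Here the role of a convex projective structure is played by a
\emph{spacelike structure}, an equivariant spacelike immersion into anti-de
Sitter space. The role of a totally geodesic boundary torus is played by a
\emph{crown boundary} (Definition~\ref{def:crown}). This is a quotient of the
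flat surface spanned by a crown in the sense of Barbot~\cite{Bar}.

\begin{theorem}\label{thm:open}
Let $M$ be as in Theorem~\ref{thm:double}. Then $M$ has spacelike structures
with crown boundary whose holonomy is arbitrarily close to the hyperbolic
holonomy.
\end{theorem}

One step of~\cite{BDL} does not carry over. There, the peripheral representation
is shown to be a smooth point of its representation variety, using the fact that
the dimension of its centralizer is the rank of the group. In $\OO(3,2)$ the
centralizer has dimension three and the rank is two. We therefore work relative
to the slice from the start, and prove no smoothness statement about the full
representation varieties.

\subsection{Gluing}
The fundamental group $\Delta$ of a crown boundary torus acts by boosts of two
orthogonal Lorentzian planes. The boost parameters are homomorphisms
$w_1,w_2\colon\Delta\to\RR$, the \emph{weights}. Each is defined up to sign, and
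the time orientation puts them in a definite order.

\begin{theorem}\label{thm:glue}
Let a closed manifold $N$ be obtained from finitely many compact
three-manifolds, each having a spacelike structure with crown boundary, by
gluing their boundary tori in pairs. Suppose that for each gluing map
$\varphi\colon T\to T'$, the weights of $T$ and $T'$ satisfy
\begin{equation}\label{eqn:match}
w_1'\circ\varphi_*=\pm w_1,\qquad w_2'\circ\varphi_*=\pm w_2 .
\end{equation}
Then $N$ is an AdS Cauchy manifold.
\end{theorem}

\subsection{Seifert blocks}
Benoist~\cite{Ben} showed that a closed indecomposable convex projective
three-manifold has no Seifert blocks. In AdS geometry they can occur, as they do
in the flat conformal structures of Kapovich~\cite{Kap93}. However, the fiber is
forced to lie in the kernel of a weight. This leads to the necessity part of
Theorem~\ref{thm:graph}, which holds in the following generality.

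\begin{theorem}\label{thm:obstruction}
Let $N$ be an AdS Cauchy manifold that carries no Thurston geometry. Then $N$ is
irreducible, and:
\begin{enumerate}
\item every Seifert block with only Seifert neighbors has charge zero;
\item the Seifert blocks can be given two colors so that every decomposing
surface with Seifert blocks on both sides has different colors on its two sides.
\end{enumerate}
\end{theorem}

The colors record whether the fiber expands or contracts toward the future in
the model structure on the block. Finally, the two kinds of block can be
combined.

\begin{theorem}\label{thm:mixed}
Let $M$ be as in Theorem~\ref{thm:double} and let $T$ be a component of
$\partial M$. There is a slope $f$ on $T$ with the following property. Let
$\Sigma$ be a compact orientable surface with $\chi(\Sigma)<0$ and at least two
boundary components. Glue one boundary torus of $\Sigma\times S^1$ to $T$ by any
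map taking the fiber to $f$. Then the double of the resulting manifold is an AdS
Cauchy manifold.
\end{theorem}

\section{Background}

\subsection{Spacelike structures}
Let $V=\RR^{3,2}$, with its bilinear form $\ip\cdot\cdot$ of signature
$(+,+,+,-,-)$. Anti-de Sitter space is $X=\{x\in V\mid\ip xx=-1\}$. The negative
definite planes in $V$ form a contractible space, and we fix a continuous choice
of orientation for them. This is a time orientation of $X$. Let $G$ be the index
two subgroup of $\OO(3,2)$ that preserves it. Note that $G$ contains the
reflection in every spacelike vector.

\begin{definition}
A \emph{spacelike structure} on a three-manifold $N$, possibly with boundary,
consists of a representation $\rho\colon\pi_1N\to G$ and a smooth
$\rho$--equivariant spacelike immersion $\dev\colon\widetilde N\to X$.
\end{definition}

An element of $G$ that fixes a piece of spacelike hypersurface pointwise is
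trivial. Hence a spacelike structure may also be given by an atlas of spacelike
embeddings into $X$ whose transition maps lie in $G$. The next two statements go
back to Mess~\cite{Mess}; see also~\cite{Bar,MST}.

\begin{proposition}\label{prop:cauchy}
A closed three-manifold is an AdS Cauchy manifold if and only if it has a
spacelike structure.
\end{proposition}

\begin{proof}
A globally hyperbolic AdS spacetime is time oriented, so it is locally modeled
on $(G,X)$. It has a smooth spacelike Cauchy hypersurface~\cite{BS}, to which we
restrict the developing map. Conversely, given a spacelike structure on $N$, the
normal exponential map induces an AdS metric $-dt^2+g_t$ on
$N\times(-\varepsilon,\varepsilon)$. As $N$ is compact, $N\times\{0\}$ is a
Cauchy hypersurface. Now pass to the maximal globally hyperbolic
extension~\cite{Mess}.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $(\dev,\rho)$ be a spacelike structure on a closed manifold $N$. Then
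$\widetilde N\cong\RR^3$ and $\dev$ is an embedding, so $\rho$ is faithful. The
image $S$ of $\dev$ has the following properties.
\begin{enumerate}
\item $\ip xy<-1$ for all distinct $x,y\in S$.
\item There is $C>0$ such that $\log\|\rho(\gamma)\|\ge|\gamma|/C-C$ for all
$\gamma\in\pi_1N$, where $|\gamma|$ is the word length.
\item If $N$ is not hyperbolic, then $S$ spans $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in S$ and a unit timelike vector $n$ orthogonal to $x$. Write the points
of $X$ as
\[
y=\sinh r\;\omega+\cosh r\,(\cos\theta\;x+\sin\theta\;n),
\]
with $\omega$ a unit vector orthogonal to $x$ and $n$. This identifies $X$ with
$\HH^3\times S^1$, with metric $g_{\HH^3}-\cosh^2r\,d\theta^2$. The projection
to $\HH^3$ does not decrease the length of spacelike vectors, and the metric
induced on $\widetilde N$ is complete. So $\widetilde N\to\HH^3$ is a covering,
hence a diffeomorphism. Thus $\dev$ is an embedding, and $S$ is the graph of a
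function $\theta$ which vanishes at the origin and satisfies
$|d\theta|<1/\cosh r$. Integrating along a ray gives
$|\theta|<\arccos(1/\cosh r)$ for $r>0$. Therefore
$-\ip xy=\cosh r\cos\theta>1$, which is~(1).

The distance from $x$ to $y$ in $S$ is at most $r$, and $r\le\log(2\|y\|)$ for
a suitable Euclidean norm on $V$. Taking $y=\rho(\gamma)x$ and applying the
\v Svarc--Milnor lemma gives~(2). If $S$ lies in a linear hyperplane, that
hyperplane is $\RR x\oplus T_xS$, which has signature $(3,1)$. Then $S$ is a
totally geodesic copy of $\HH^3$ and $N$ is hyperbolic.
\end{proof}

\subsection{Crown boundary}
A \emph{crown frame} consists of an orthogonal splitting
$V=E_1\oplus E_2\oplus\RR c$, with $E_i$ of signature $(1,1)$ and $\ip cc=1$,
together with unit speed parametrizations $\ell_i\colon\RR\to E_i$ of one branch
of each hyperbola $E_i\cap X$. We require the pair $(\ell_1(0),\ell_2(0))$ to be
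positively oriented. For $0<\theta<\pi/2$, put
\[
F(x,y,r,\theta)=\cosh r\,\bigl(\cos\theta\;\ell_1(x)+\sin\theta\;\ell_2(y)\bigr)
+\sinh r\;c .
\]
These are coordinates on an open subset of $X$, in which the metric is
\[
dr^2-\cosh^2r\,d\theta^2+\cosh^2r\,(\cos^2\theta\,dx^2+\sin^2\theta\,dy^2).
\]
The group $A\cong\RR^2$ of boosts of $E_1$ and $E_2$ acts by translating
$(x,y)$. The $A$--invariant hypersurface $\theta=\theta(r)$ is spacelike exactly
when
\begin{equation}\label{eqn:spacelike}
|\theta'(r)|<1/\cosh r .
\end{equation}

\begin{definition}\label{def:crown}
A spacelike structure on a compact manifold $M$ has \emph{crown boundary} if
each boundary component is a torus $T$ with the following property. Let
$\widetilde T$ be a lift of $T$, with stabilizer $\Delta$. There is a crown
frame for which $\rho$ maps $\Delta$ isomorphically to a lattice in $A$, and
$\dev$ maps a $\Delta$--invariant neighborhood of $\widetilde T$
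diffeomorphically onto
\[
\{F(x,y,r,\theta(r))\mid (x,y)\in\RR^2,\ -\varepsilon<r\le0\},
\]
for some $\varepsilon>0$ and some smooth function with $\theta(0)=\pi/4$. The
\emph{weights} of $T$ are the two coordinates $w_1,w_2$ of
$\rho\colon\Delta\to A\cong\RR^2$.
\end{definition}

Reversing the parametrization of $\ell_i$ changes the sign of $w_i$. The order
of the weights is fixed by the orientation requirement on the frame.

\subsection{Blocks and charges}\label{ssec:blocks}
Let $N$ be closed and irreducible, and suppose it carries no Thurston geometry.
We use its geometric decomposition along tori and Klein bottles~\cite{AFW}. Each
Seifert block $B$ fibers over a hyperbolic orbifold $\mathcal O$ with boundary.
The regular fiber $f$ generates an infinite cyclic normal subgroup of $\pi_1B$,
and the centralizer of $f$ contains a non-abelian free group.

The decomposition lifts to a decomposition of $\widetilde N$ along planes, dual
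to a tree. The stabilizers of two adjacent lifted blocks intersect in a group
$\Delta\cong\ZZ^2$, which we call a \emph{torus group}. If both blocks are
Seifert, their fibers are linearly independent in $\Delta$. Kapovich--Leeb
\cite[Theorem~1.1]{KL} give a bilipschitz homeomorphism, preserving the
decompositions, from $\widetilde N$ to the universal cover of a compact
non-positively curved manifold. In particular, \emph{torus groups are
undistorted in $\pi_1N$}.

Suppose that all the neighbors of a Seifert block $B$ are Seifert. Dehn fill
each boundary torus of $B$ along the adjacent fiber. The fibration extends over
the resulting closed manifold $\widehat B$, and its Euler number is the
\emph{charge} of $B$; see~\cite{LW,HaP}.

\begin{lemma}\label{lem:charge}
The block $B$ has charge zero if and only if there is a homomorphism
$\tau\colon\pi_1B\to\Isom(\RR)$ that sends $f$ to a non-trivial translation and
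kills all the adjacent fibers.
\end{lemma}

\begin{proof}
Such a $\tau$ is a homomorphism on $\pi_1\widehat B$. Use the standard
presentation of this group. There are generators $c_j$ commuting with $f$, with
relations $c_j^{\alpha_j}f^{\beta_j}=1$, where $\alpha_j=1$ is allowed. If the
base is orientable, the other generators $a_i,b_i$ commute with $f$, and
$\prod[a_i,b_i]\prod c_j=1$. If it is not, the other generators $a_i$ conjugate
$f$ to $f^{-1}$, and $\prod a_i^2\prod c_j=1$. The Euler number is
$-\sum\beta_j/\alpha_j$.

Suppose $\tau(f)$ is the translation by $L\ne0$. The relations other than the
last hold exactly when $\tau(c_j)$ is the translation by $-L\beta_j/\alpha_j$,
and the other generators go to translations in the orientable case and to
reflections in the non-orientable case. The last relation then reads
$\sum\beta_j/\alpha_j=0$.
\end{proof}

\section{Extending deformations of the boundary}\label{sec:extend}

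In this section and the next, $M$ is a compact manifold with boundary tori
$T_1,\dots,T_k$, $k\geq1$, whose interior is hyperbolic of finite volume. Write
$\Gamma=\pi_1M$ and $\Delta_j=\pi_1T_j$. Fix a unit timelike vector $n\in V$ and
regard the hyperbolic holonomy as a representation
$\rho_0\colon\Gamma\to\SO_0(3,1)\subset G$ fixing $n$.

\subsection{Cohomology}
For $a,b\in V$, define $a\wedge b$ in the Lie algebra $\g$ of $G$ by
$(a\wedge b)z=\ip bz\,a-\ip az\,b$. As a $\Gamma$--module,
$\g=\h\oplus\vv$, where $\h=\mathfrak{so}(3,1)$ and
$\vv=n^\perp\wedge n\cong\RR^{3,1}$. For $W=\h$, $\vv$ or $\g$, consider the
exact sequence
\[
H^1(M;W)\xrightarrow{\ \res\ }H^1(\partial M;W)\xrightarrow{\ \delta\ }
H^2(M,\partial M;W).
\]
We use the following standard consequences of Poincar\'e duality; see~\cite{HeP}.
The cup product makes $H^1(\partial M;W)=\bigoplus_jH^1(T_j;W)$ an orthogonal
sum of symplectic spaces, and the image of $\res$ is Lagrangian. The map
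$\delta$ is the transpose of $\res$, so it is onto when $\res$ is injective.
Finally, $\dim H^1(T_j;W)=2\dim H^0(T_j;W)$, which is $4$ for $\h$ and $2$ for
$\vv$.

We also need the infinitesimal rigidity of the hyperbolic structure, in the
following form~\cite[Proposition~3.3]{HeP}. Choose a primitive element
$\mu_j\in\Delta_j$ for each $j$. Then
\begin{equation}\label{eqn:weil}
H^1(M;\h)\longrightarrow\textstyle\bigoplus_jH^1(\langle\mu_j\rangle;\h)
\quad\text{is injective.}
\end{equation}

\begin{definition}
The manifold $M$ is \emph{infinitesimally AdS rigid rel boundary} if
$\res\colon H^1(M;\vv)\to H^1(\partial M;\vv)$ is injective.
\end{definition}

The next lemma is known from the work of Kapovich~\cite{Kap94} and
Scannell~\cite{Sca02}. The one after it is an argument from~\cite{BDL}.

\begin{lemma}\label{lem:twobridge}
If $\Gamma$ is generated by two parabolic elements, then $M$ is infinitesimally
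AdS rigid rel boundary. This applies to the exteriors of hyperbolic two-bridge
knots and links.
\end{lemma}

\begin{proof}
A cocycle whose class vanishes on $\partial M$ sends each of the two generators
$\gamma$ into the image of $\rho_0(\gamma)-1$ on $\RR^{3,1}$, which is a plane.
So such cocycles form a space of dimension at most four. This space contains the
coboundaries, which have dimension four since $\Gamma$ fixes no non-zero vector
of $\RR^{3,1}$.
\end{proof}

\begin{lemma}\label{lem:allcusps}
The image of $H^1(M;\vv)$ in $\bigoplus_jH^1(T_j;\vv)$ contains an element all
of whose components are non-zero.
\end{lemma}

\begin{proof}
The image is isotropic of dimension $k$, so it does not lie in the sum of $k-1$
of the factors, which is symplectic of dimension $2k-2$. A real vector space is
not a finite union of proper subspaces.
\end{proof}

\subsection{Transversality relative to the boundary}
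Let $P$ be a finite dimensional vector space, and let
$\phi_j\colon P\to\Hom(\Delta_j,G)$ be smooth maps with
$\phi_j(0)=\rho_0|_{\Delta_j}$. Differentiating at $0$ gives a linear map
$\dot\phi\colon P\to H^1(\partial M;\g)$. The following is a relative form of
the usual Kuranishi reduction.

\begin{proposition}\label{prop:extend}
Suppose that $\delta\circ\dot\phi$ is onto, and let $\xi$ lie in its kernel.
Then there are smooth paths $\xi_t\in P$, $\rho_t\in\Hom(\Gamma,G)$ and
$g_{j,t}\in G$, starting at $0$, $\rho_0$ and $1$, such that
$\frac{d}{dt}\big|_{t=0}\xi_t=\xi$ and
\[
\rho_t|_{\Delta_j}=g_{j,t}\,\phi_j(\xi_t)\,g_{j,t}^{-1}\qquad(1\le j\le k).
\]
\end{proposition}

\begin{proof}
Triangulate $M$ and order the vertices. A \emph{labeling} assigns an element
$g_{ab}\in G$ to each edge $a<b$. Its curvature on a triangle $a<b<c$ is
$R_{abc}=g_{ab}g_{bc}g_{ac}^{-1}$. A labeling with trivial curvature defines a
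representation of $\Gamma$. Choose a maximal tree of $M$ containing a maximal
tree of each $T_j$. After conjugating, we may assume that this tree is used to
include $\Delta_j$ in $\Gamma$. Then $\rho_0$ determines a flat labeling $g^0$
of $M$, and each $z\in P$ determines, through the $\phi_j(z)$, a flat labeling
of $\partial M$. All of these are trivial on the edges of the tree.

Let $C^i$ denote the simplicial $i$--cochains of $(M,\partial M)$ with
coefficients in $\g$ twisted by $g^0$, and let $Z^2\subset C^2$ be the cocycles.
Given $(z,\zeta)\in P\times C^1$, label $\partial M$ according to $z$, and label
every other edge by $\exp(\zeta_{ab})g^0_{ab}$. The curvature is trivial on
$\partial M$, so its logarithm defines a smooth map
\[
\Psi\colon P\times C^1\to C^2
\]
near the origin, with $\Psi(0)=0$. Its derivative at the origin sends
$(z,\zeta)$ to $d(\tilde z+\zeta)$, where $\tilde z$ is the extension by zero of
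a cocycle on $\partial M$ representing $\dot\phi(z)$. This is a relative cocycle
in the class $\delta\dot\phi(z)$. By hypothesis, then, the image of $D\Psi$ is
exactly $Z^2$. Moreover, the kernel of $D\Psi$ projects onto the kernel of
$\delta\circ\dot\phi$.

Choose a complement $Y$ to $Z^2$ in $C^2$. Near the origin, $\Psi^{-1}(Y)$ is a
submanifold with tangent space $\ker D\Psi$. We claim that $\Psi$ vanishes on
it. Every labeling satisfies, on each tetrahedron $a<b<c<e$, the identity
\[
R_{abc}\,R_{ace}=(g_{ab}\,R_{bce}\,g_{ab}^{-1})\,R_{abe}.
\]
For a labeling $g$ near $g^0$ and a small $\eta\in C^2$, define
$\beta(g,\eta)\in C^3$ by
\[
\beta(g,\eta)_{abce}=\log\bigl(\exp(\eta_{abc})\exp(\eta_{ace})
\exp(-\eta_{abe})\exp(-\Ad_{g_{ab}}\eta_{bce})\bigr).
\]
Then $\beta(g,0)=0$, and the identity says that $\beta(g,\log R)=0$. The
derivative of $\beta$ in $\eta$ at $(g^0,0)$ is $-d$, which is injective on $Y$.
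So for all $g$ near $g^0$, the map $\beta(g,\cdot)$ is injective on a fixed
neighborhood of $0$ in $Y$. Hence $\log R\in Y$ forces $\log R=0$, as claimed.

Take a smooth path in $\Psi^{-1}(Y)$ through the origin whose velocity projects
to $\xi$. Its labelings are flat and define $\rho_t$. The element $g_{j,t}$ is
the product of the labels along the path in the tree from the base vertex to
$T_j$.
\end{proof}

\section{Split peripheral holonomy}\label{sec:slice}

We now choose the maps $\phi_j$. Fix a cusp and drop the index $j$. Let
$p\in n^\perp$ be a null vector fixed by $\rho_0(\Delta)$. Choose a null vector
$p'\in n^\perp$ with $\ip p{p'}=-1$, and let $E$ be the Euclidean plane
orthogonal to $p$, $p'$ and $n$. Then
$\rho_0(\gamma)=\exp(u_0(\gamma)\wedge p)$ for $\gamma\in\Delta$, where
$u_0\colon\Delta\to E$ is an isomorphism onto a lattice.

Let $\Sym(E)$ be the plane of traceless symmetric endomorphisms of $E$. For
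$K\in\Sym(E)$, with eigenvalues $\pm s$, $s\ge0$, define a linear map
$Z_K\colon E\to\g$ by
\[
Z_K(e)=e\wedge p+Ke\wedge n+\tfrac{s^2}{2}\,e\wedge p' .
\]
It is polynomial in $K$, because $s^2=-\det K$. Put
\[
o(r)=\tfrac1{\sqrt2}(e^rp+e^{-r}p'),\qquad D_K(e,r)=\exp(Z_K(e))\,o(r).
\]
The map $D_0$ gives horospherical coordinates on $\HH^3\subset X\cap n^\perp$,
with the cusp at $r=+\infty$. The next lemma says that for $K\neq0$ the same
formula reaches a crown boundary at a finite value of $r$.

\begin{lemma}\label{lem:slice}
The image of $Z_K$ is an abelian subalgebra. If $K\ne0$, there are a crown frame
and an orthonormal basis $e_1,e_2$ of $E$ such that $\exp Z_K(xe_1+ye_2)$ is the
element $(\sqrt2sx,\sqrt2sy)$ of $A$, and
\[
D_K(xe_1+ye_2,r)=F\bigl(\sqrt2sx,\sqrt2sy,\,r-r_s,\,\pi/4\bigr),\qquad
r_s=\log(\sqrt2/s).
\]
\end{lemma}

\begin{proof}
The case $K=0$ is clear. Otherwise, let $e_1,e_2$ be unit eigenvectors of $K$
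for $s$ and $-s$, and set
\[
a_1=\frac{p+sn+\frac{s^2}2p'}{\sqrt2\,s},\qquad
a_2=\frac{p-sn+\frac{s^2}2p'}{\sqrt2\,s},\qquad
c=\frac{p-\frac{s^2}2p'}{s}.
\]
These vectors are mutually orthogonal and orthogonal to $E$, with
$\ip{a_i}{a_i}=-1$ and $\ip cc=1$. We have
$Z_K(e_i)=\sqrt2s\;e_i\wedge a_i$. The planes $E_i$ spanned by $e_i$ and $a_i$
are orthogonal, so these two elements commute. Let
$\ell_i(x)=\exp(x\,e_i\wedge a_i)a_i=\cosh x\;a_i-\sinh x\;e_i$. Since
$(a_1+a_2)/\sqrt2=p/s+sp'/2$, we find
\[
o(r)=\cosh(r-r_s)\,\frac{a_1+a_2}{\sqrt2}+\sinh(r-r_s)\,c .
\]
The formula follows. If $(a_1,a_2)$ is negatively oriented, exchange the indices
$1$ and $2$.
\end{proof}

Let $U$ be the plane of homomorphisms $u\colon\Delta\to E$ with $u(\mu)=0$,
where $\mu$ is as in~\eqref{eqn:weil}. By Lemma~\ref{lem:slice}, the formula
\[
\phi(u,K)(\gamma)=\exp Z_K\bigl(u_0(\gamma)+u(\gamma)\bigr)
\]
defines a smooth map $\phi\colon U\oplus\Sym(E)\to\Hom(\Delta,G)$. This is our
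four-dimensional slice.

\begin{lemma}\label{lem:tangent}
The derivative of $\phi$ at the origin maps $U$ injectively to classes in
$H^1(T;\h)$ that vanish on $\langle\mu\rangle$. It maps $\Sym(E)$ isomorphically
onto $H^1(T;\vv)$.
\end{lemma}

\begin{proof}
The cocycle associated to $u\in U$ is $\gamma\mapsto u(\gamma)\wedge p$, which
vanishes on $\mu$. If it is the coboundary of an element of $\h$, that element
centralizes $\rho_0(\mu)$. It therefore lies in $E\wedge p$ and centralizes
$\rho_0(\Delta)$, so $u=0$.

Identify $\vv$ with $n^\perp$. The cocycle associated to $K$ is
\[
\gamma\longmapsto\int_0^1\exp\bigl(t\,u_0(\gamma)\wedge p\bigr)\,Ku_0(\gamma)\,dt
\ \equiv\ Ku_0(\gamma)\pmod{\RR p}.
\]
The coboundary of $v\in n^\perp$ is congruent to $\pm\ip vp\,u_0(\gamma)$ modulo
$\RR p$. So the cocycle is a coboundary only if $K$ is scalar, that is, zero.
Both spaces have dimension two.
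\end{proof}

\begin{theorem}\label{thm:split}
Suppose $M$ is infinitesimally AdS rigid rel boundary. Then there is a smooth
path $\rho_t\in\Hom(\Gamma,G)$ through $\rho_0$ such that, for each $j$,
\[
\rho_t|_{\Delta_j}=g_{j,t}\,\phi_j(u_{j,t},K_{j,t})\,g_{j,t}^{-1}.
\]
Here $(g_{j,t},u_{j,t},K_{j,t})$ is a smooth path starting at $(1,0,0)$, and
$K_{j,t}\neq0$ for all small $t\ne0$.
\end{theorem}

\begin{proof}
Let $P$ be the sum of the spaces $U\oplus\Sym(E)$ over all the cusps. By
Lemma~\ref{lem:tangent}, $\dot\phi$ maps $P$ isomorphically onto
$\mathcal U\oplus H^1(\partial M;\vv)$, where
$\mathcal U\subset H^1(\partial M;\h)$ has dimension $2k$.
By~\eqref{eqn:weil}, $\mathcal U$ meets the image of $H^1(M;\h)$ trivially. That
image has dimension $2k$, so the two subspaces are complementary. Again
by~\eqref{eqn:weil}, $\res$ is injective on $H^1(M;\h)$. Hence $\delta$ maps
$\mathcal U$ onto $H^2(M,\partial M;\h)$. By the rigidity hypothesis, $\delta$
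maps $H^1(\partial M;\vv)$ onto $H^2(M,\partial M;\vv)$. Thus
$\delta\circ\dot\phi$ is onto.

By Lemma~\ref{lem:allcusps}, its kernel contains a vector $\xi$ whose component
in each $\Sym(E)$ is non-zero. Apply Proposition~\ref{prop:extend} to $\xi$.
\end{proof}

\section{Geometry of manifolds with crown boundary}

To pass from representations to spacelike structures, we use the following form
of the Ehresmann--Thurston principle.

\begin{lemma}\label{lem:ET}
Let $(\dev,\rho)$ be a spacelike structure on a compact manifold $M$, and let
$\rho_m\to\rho$. Suppose given smooth $\rho_m$--equivariant maps $d_m$, from the
preimage in $\widetilde M$ of a collar of $\partial M$ to $X$, which converge to
$\dev$ in the $C^1$ topology on compact sets. Then for large $m$ there is a
spacelike structure $(\dev_m,\rho_m)$ with $\dev_m=d_m$ near the boundary.
\end{lemma}

\begin{proof}
Cover $M$ by the collar and by finitely many balls whose closures miss
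$\partial M$. For each ball, restrict $\dev$ to one lift and extend it
$\rho_m$--equivariantly to the other lifts. Regard these maps and $d_m$ as maps
to $V$, and add them using a partition of unity on $M$. The sum $y_m$ is
$\rho_m$--equivariant, equals $d_m$ near the boundary, and converges to $\dev$
in the $C^1$ topology on a compact fundamental domain. For large $m$, the map
$\dev_m=y_m/\sqrt{-\ip{y_m}{y_m}}$ is therefore a spacelike immersion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Rescale the vectors $p,p'$ at each cusp so that the regions $r>-1$ cover
disjoint embedded cusp neighborhoods. Identify $M$ with the complement of the
neighborhoods $r>0$. Its hyperbolic structure is a spacelike structure with
holonomy $\rho_0$. On a lift $(\Delta_j\otimes\RR)\times(-1,0]$ of the $j$th
collar, the developing map is $(v,r)\mapsto D_0(u_0(v),r)$.

Let $\rho_t$ be given by Theorem~\ref{thm:split}, and define on this lift
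\[
d_t(v,r)=g_{j,t}\,D_{K_{j,t}}\bigl(u_0(v)+u_{j,t}(v),\,r\bigr).
\]
This map is equivariant for $\rho_t|_{\Delta_j}$ and depends smoothly on $t$.
Extend it equivariantly to the other lifts. For small $t>0$,
Lemma~\ref{lem:ET} gives a spacelike structure on $M$ with holonomy $\rho_t$
that agrees with $d_t$ near the boundary. Let $s>0$ be the positive eigenvalue
of $K_{j,t}$. It is small, so $r_s>0$. Attach the collar $T_j\times[0,r_s]$ to
$M$, and extend the developing map over it by the formula for $d_t$. By
Lemma~\ref{lem:slice} and~\eqref{eqn:spacelike}, the extension is a spacelike
immersion with crown boundary. The enlarged manifold is diffeomorphic to $M$.
\end{proof}

\begin{lemma}\label{lem:openness}
The holonomies of spacelike structures with crown boundary on a compact manifold
$M$ form an open subset of $\Hom(\pi_1M,G)$.
\end{lemma}

\begin{proof}
Let $\rho$ be such a holonomy and $\Delta$ a boundary group. Some element of
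$\rho(\Delta)$ has five distinct real eigenvalues. For $\rho'$ near $\rho$, the
eigenlines of this element persist, and they are preserved by $\rho'(\Delta)$.
So there is $g\in G$ near $1$ such that $\rho'(\Delta)$ is a lattice in
$gAg^{-1}$, with weights $w_i'$ near $w_i$. Apply Lemma~\ref{lem:ET} to the maps
$(v,r)\mapsto gF(w_1'(v),w_2'(v),r,\theta(r))$.
\end{proof}

\section{Gluing spacelike structures}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Consider one gluing map $\varphi\colon T\to T'$, and choose crown frames for
lifts of $T$ and $T'$. After reversing some of the $\ell_i'$, we may assume that
both signs in~\eqref{eqn:match} are positive. Define $g\in\OO(3,2)$ by
\[
g\,\ell_1'(x)=\ell_1(x),\qquad g\,\ell_2'(y)=\ell_2(y),\qquad g\,c'=-c .
\]
Both frames are positively oriented, so $g\in G$. By~\eqref{eqn:match},
$g\rho'(\varphi_*\gamma)g^{-1}=\rho(\gamma)$ for all $\gamma\in\pi_1T$. The
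element $g$ identifies the two flat surfaces $\{r=0,\ \theta=\pi/4\}$, and this
identification descends to a diffeomorphism $T\to T'$ inducing $\varphi_*$. It
is therefore isotopic to $\varphi$, and we use it for the gluing.

The collar of $T$ lies in $r\le0$, and $g$ moves the collar of $T'$ into
$r\ge0$. Together they form the hypersurface $\theta=\theta(r)$ for a continuous
function on an interval around $0$. This function is smooth on each side of $0$
and satisfies~\eqref{eqn:spacelike}, also for the one-sided derivatives at $0$.
Modify it on a smaller interval so that it becomes smooth and still
satisfies~\eqref{eqn:spacelike}. The modified hypersurface is spacelike and
$A$--invariant. It provides charts on a neighborhood of $T$ in $N$ whose
transition maps to the charts of the two pieces lie in $G$. Doing this for every
torus gives a spacelike structure on $N$, and Proposition~\ref{prop:cauchy}
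applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
Put the same structure from Theorem~\ref{thm:open} on both copies of $M$. The
identity map satisfies~\eqref{eqn:match}.
\end{proof}

\section{Seifert blocks}

\subsection{Obstructions}
Let $N$ be a closed manifold that carries no Thurston geometry, and let
$(\dev,\rho)$ be a spacelike structure on $N$. By Lemma~\ref{lem:graph}, the
universal cover of $N$ is $\RR^3$, so $N$ is irreducible. Let $S$ be the image
of $\dev$, and let $\mathcal C\subset V$ be the closed convex cone generated by
$S$. By the same lemma, $\mathcal C$ is invariant, has non-empty interior, and
satisfies
\begin{equation}\label{eqn:cone}
\ip xy\le0\qquad\text{for all }x,y\in\mathcal C .
\end{equation}

\begin{lemma}\label{lem:torus}
Let $\Delta$ be a torus group. There are a $\Delta$--invariant orthogonal
splitting $V=E_1\oplus E_2\oplus\RR c$, with $E_i$ of signature $(1,1)$, and a
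basis $w_1,w_2$ of $\Hom(\Delta,\RR)$ with the following property. Each
$\gamma\in\Delta$ preserves the two null lines of $E_i$, and acts on them with
eigenvalues of absolute values $e^{w_i(\gamma)}$ and $e^{-w_i(\gamma)}$.
\end{lemma}

\begin{proof}
Since $\Delta$ is abelian, $V$ is a direct sum of invariant subspaces $V_w$,
$w\in\Hom(\Delta,\RR)$, such that all eigenvalues of $\rho(\gamma)$ on $V_w$
have absolute value $e^{w(\gamma)}$. The form pairs $V_w$ perfectly with
$V_{-w}$, and trivially with the other summands. For a generic $\gamma$, the sum
of the $V_w$ with $w(\gamma)>0$ is isotropic, so it has dimension at most two.

As $\Delta$ is undistorted, Lemma~\ref{lem:graph}(2) applied to the powers of
$\gamma$ gives a constant $C'$ such that $\max_ww(\gamma)\ge\|\gamma\|/C'$. Here
$w$ ranges over the indices with $V_w\neq0$, and $\|\cdot\|$ is a norm on
$\Delta\otimes\RR$. These indices cannot all be multiples of one homomorphism,
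since any homomorphism $\Delta\to\RR$ is bounded on some unbounded sequence. So
the non-zero indices are $\pm w_1,\pm w_2$ with $w_1,w_2$ independent, and the
four corresponding subspaces are lines. Put $E_i=V_{w_i}\oplus V_{-w_i}$.
\end{proof}

In particular, the square of each element of $\Delta$ acts by boosts on $E_1$
and $E_2$, and fixes $c$.

\begin{lemma}\label{lem:fiber}
Let $B$ be a Seifert block of $\widetilde N$ with fiber $f$, and let $\Delta$ be
one of its torus groups. Then exactly one of $w_1(f)$, $w_2(f)$ is zero.
\end{lemma}

\begin{proof}
They are not both zero, since $w_1,w_2$ is a basis. Suppose that neither is
zero. Let $H$ be the centralizer of $f$ in $\pi_1N$. We show that $\rho(H)$ is
virtually abelian. This is a contradiction, since $\rho$ is faithful and $H$
contains a non-abelian free group.

If $|w_1(f)|\ne|w_2(f)|$, then $\rho(f^2)$ has five distinct real eigenvalues,
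and $\rho(H)$ is abelian. Otherwise $\rho(f^2)$ has eigenvalues
$\lambda>1>\lambda^{-1}$ with eigenspaces $P^+$, $\RR c$ and $P^-$, where
$P^\pm$ are dual isotropic planes. The projection of $x\in\mathcal C$ to $P^\pm$
is $\lim_{m\to\infty}\lambda^{-m}\rho(f)^{\pm2m}x$, so it lies in $\mathcal C$.
Hence the closed convex cones $\mathcal C^\pm=\mathcal C\cap P^\pm$ have
non-empty interior in $P^\pm$. If $\mathcal C^+$ contained a line, that line
would be orthogonal to $\mathcal C^-$ by~\eqref{eqn:cone}, and so to $P^-$,
which is impossible. Thus $\mathcal C^+$ has exactly two extreme rays. A
subgroup of index at most two in $H$ preserves each of them. It then also
preserves the two dual lines in $P^-$ and the line $\RR c$, so its image is
abelian.
\end{proof}

Let $E(B)$ be the sum of the eigenspaces of $\rho(f)$ whose eigenvalues have
absolute value different from $1$. This plane depends only on $B$, and
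$E(\gamma B)=\rho(\gamma)E(B)$. By Lemma~\ref{lem:fiber}, it is one of
$E_1,E_2$ for every torus group of $B$, and $\rho(f^2)$ is the identity on
$E(B)^\perp$. For $x\in V$, write $x_B$ for the orthogonal projection of $x$ to
$E(B)$.

\begin{lemma}\label{lem:timelike}
For every $x\in S$, the vector $x_B$ is timelike and lies in $\mathcal C$.
\end{lemma}

\begin{proof}
Let $\lambda>1$ be the largest eigenvalue of $\rho(f^2)$. Then
\[
\ip x{\rho(f^2)x}=-1+\Bigl(\frac{\lambda+\lambda^{-1}}2-1\Bigr)\ip{x_B}{x_B},
\]
and the left side is less than $-1$ by Lemma~\ref{lem:graph}(1). So $x_B$ is
timelike. It is the sum of the two limits
$\lim_{m\to\infty}\lambda^{-m}\rho(f)^{\pm2m}x$, and both lie in $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Let $B,B'$ be adjacent Seifert blocks of $\widetilde N$, with fibers $f,f'$ in
their common torus group. These fibers are independent, so the same $w_i$ cannot
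vanish on both. Therefore $\{E(B),E(B')\}=\{E_1,E_2\}$. It follows that
$\rho(f')$ preserves the two null lines of $E(B)$ and has eigenvalues of
absolute value $1$ on them. Their product is $1$, so $\rho(f')$ acts on $E(B)$
by $\pm1$.

The stabilizer of $B$ acts on $E(B)$. This gives a homomorphism to
$\OO(1,1)/\{\pm1\}\cong\Isom(\RR)$ which sends $f$ to a non-trivial translation
and kills the fiber of every Seifert neighbor. Lemma~\ref{lem:charge} now
gives~(1).

For~(2), let $x\in S$. By Lemma~\ref{lem:timelike}, $(x_B,x_{B'})$ is an
orthogonal basis of a negative definite plane. Let $\epsilon(B,B')=\pm1$ be its
orientation. This sign does not depend on $x$, since $S$ is connected. It is
invariant under $\pi_1N$, since $\rho$ takes values in $G$. Clearly
$\epsilon(B',B)=-\epsilon(B,B')$.

Let $B''$ be another Seifert neighbor of $B$. The vectors $x_{B'}$ and $x_{B''}$
are timelike and lie in $E(B)^\perp$, which has signature $(2,1)$. Their inner
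product is non-positive by Lemma~\ref{lem:timelike} and~\eqref{eqn:cone}. So
they lie in the same component of the timelike cone of $E(B)^\perp$, and
$\epsilon(B,B')=\epsilon(B,B'')$. Color $B$ by this common sign, and give a
fixed color to the Seifert blocks with no Seifert neighbor. The coloring is
invariant, so it descends to $N$ and has the required property.
\end{proof}

\subsection{Spacelike structures on Seifert blocks}

\begin{lemma}\label{lem:seifert}
Let $B$ be a compact Seifert manifold with boundary, over a hyperbolic orbifold
$\mathcal O$ and with regular fiber $f$. Suppose given:
\begin{itemize}
\item a homomorphism $\tau\colon\pi_1B\to\Isom(\RR)$ sending $f$ to a
non-trivial translation;
\item for each boundary torus $T$, a homomorphism $\nu_T\colon\pi_1T\to\RR$ with
kernel $\langle f\rangle$;
\item an index $i\in\{1,2\}$.
\end{itemize}
Then $B$ has a spacelike structure with crown boundary in which the weights of
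each $T$ are $w_i=\pm\tau|_{\pi_1T}$ and $w_{3-i}=\pm\nu_T$.
\end{lemma}

Here $\tau(\pi_1T)$ commutes with $\tau(f)$, so it consists of translations and
we regard it as a subgroup of $\RR$.

\begin{proof}
The orbifold $\mathcal O$ has a hyperbolic structure with geodesic boundary of
any prescribed positive lengths~\cite[Chapter~13]{Thu}. Choose the length of the
circle under $T$ to be the positive generator of the image of $\nu_T$. Let
$\pi_1B$ act on $\widetilde{\mathcal O}\times\RR\subset\HH^2\times\RR$, by the
holonomy of $\mathcal O$ on the first factor and by $\tau$ on the second. This
action is proper and cocompact, since $\langle f\rangle$ acts properly and
cocompactly on $\RR$. It is free, since $\pi_1B$ is torsion-free. The quotient
has the same fundamental group and peripheral structure as $B$, and we identify
it with $B$ by Waldhausen's theorem~\cite{Wal}.

Write $V=\RR^{2,1}\oplus\RR^{1,1}$. Regard $\HH^2$ as one sheet of
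$X\cap\RR^{2,1}$, and let $\ell$ be a unit speed parametrization of one branch
of $X\cap\RR^{1,1}$. The map
\[
(z,y)\longmapsto\bigl(z+\ell(y)\bigr)/\sqrt2
\]
is a spacelike embedding of $\HH^2\times\RR$ into $X$. It is equivariant for an
inclusion of $\Isom(\HH^2)\times\Isom(\RR)$ in $G$. So it defines a spacelike
structure on $B$.

Let $\ell'$ be a boundary geodesic of $\widetilde{\mathcal O}$, with outward
unit normal $c$. Nearby points of $\widetilde{\mathcal O}$ are
$z=\cosh\sigma\;\ell'(x)+\sinh\sigma\;c$ with $\sigma\le0$. In the frame formed
by $\ell$, $\ell'$ and $c$, the embedding is given by
$\sinh r=\sinh\sigma/\sqrt2$ and $\tan\theta=(\cosh\sigma)^{\pm1}$, the sign
depending on the order of $\ell$ and $\ell'$. This is a crown boundary. The
weight along $\ell$ is $\pm\tau$ and the weight along $\ell'$ is $\pm\nu_T$.

The orientation of the pair $(\ell(y),z)$ is the same for all $z\in\HH^2$ and
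all $y$, and it is reversed when $\ell$ is replaced by $-\ell$. So we may choose
the branch in such a way that $\ell$ has index $i$ in the frame at every
boundary torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The conditions are necessary by Theorem~\ref{thm:obstruction}. Conversely, let
$N$ be chargeless and bipartite, with colors $1$ and $2$. For each block $B$,
choose $\tau_B$ as in Lemma~\ref{lem:charge}. Let $T$ be a boundary torus of
$B$, with the block $B'$ on its other side. The restriction of $\tau_{B'}$ to
$\pi_1T$ is non-zero and kills the fiber of $B$, so its kernel is generated by
that fiber. Take this restriction as $\nu_T$, and apply Lemma~\ref{lem:seifert}
to $B$ with $i$ equal to its color.

If $B$ has color $1$ and $B'$ has color $2$, the ordered weights of $T$ are
$(\pm\tau_B,\pm\tau_{B'})$ as seen from either side. Thus~\eqref{eqn:match}
holds, and Theorem~\ref{thm:glue} applies.
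\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:virtual}]
Being virtually compact special is invariant under passing to and from finite
covers. By~\cite{HaP}, it is equivalent to being chargeless. The tree dual to
the decomposition of $\widetilde N$ has a two-coloring, and a subgroup of index
at most two in $\pi_1N$ preserves it. The corresponding cover is bipartite. Now
apply Theorem~\ref{thm:graph}.
\end{proof}

\subsection{Application: mixed manifolds}
By Lemma~\ref{lem:fiber}, a Seifert block can be attached to a hyperbolic one
only if a weight has rational kernel. We show that this can be arranged.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Let $\gamma_1,\gamma_2$ generate $\pi_1T$. Along the path $\rho_t$ in the proof
of Theorem~\ref{thm:open}, follow one weight $w$ of $T$ continuously. It is
non-zero for $t>0$ and tends to zero with $t$, by Lemma~\ref{lem:slice}. So it
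fails to be locally constant at some small $t_1>0$. By
Lemma~\ref{lem:openness}, $\rho_{t_1}$ has a connected semialgebraic
neighborhood $\mathcal W$ in $\Hom(\Gamma,G)$ consisting of holonomies of
structures with crown boundary. If $\mathcal W$ is small, the eigenline carrying
$w$ varies continuously on it. The eigenvalues on this line give a continuous,
non-constant, semialgebraic map
\[
\mathcal W\to\RR_{>0}^2,\qquad
\rho\mapsto\bigl(e^{w(\gamma_1)},e^{w(\gamma_2)}\bigr).
\]
Its image contains a semialgebraic arc.

Suppose that the line $\ker w\subset\pi_1T\otimes\RR$ is irrational at every
point of $\mathcal W$. Then it is constant, by connectedness. The arc therefore
lies in a curve $y=x^\alpha$ with $\alpha$ irrational. This is impossible, since
no arc of such a curve is algebraic. Hence some structure on $M$ with crown
boundary has a weight $w$ on $T$ that kills a primitive element $f$. Let $w'$ be
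the other weight. Then $w'(f)\ne0$, and the kernel of $w$ in $\pi_1T$ is
$\langle f\rangle$.

Now glue $B=\Sigma\times S^1$ to $T$ so that the fiber is $f$. Since $\Sigma$
has at least two boundary components, $H_1(T;\RR)\to H_1(B;\RR)$ is injective.
So $w'$ extends to a homomorphism $\tau\colon\pi_1B\to\RR$. Apply
Lemma~\ref{lem:seifert} with this $\tau$, with $\nu_T=w$, with any choices on
the other boundary tori, and with $i$ the index of $w'$. The gluing of $B$ to
$M$ then satisfies~\eqref{eqn:match}. So do the identity gluings between two
copies of $M\cup B$, and Theorem~\ref{thm:glue} completes the proof.
\end{proof}

\end{document}
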